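\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\tX}{\widetilde{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Extremality of the minimal resolution]{The minimal resolution is extremal among symplectic fillings of a normal surface singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimal resolution of an arbitrary normal surface singularity minimizes $2e+3\sigma$ among the minimal symplectic fillings of its link, and that it is the only minimizer up to symplectic deformation. For a rational singularity, we show that every minimal filling arises from the minimal resolution by replacing subconfigurations of average self-intersection at least $-4$. It follows that every minimal filling of a rational singularity is a rational blowdown of the minimal resolution if all exceptional curves have self-intersection at most $-4$, and that the filling is unique if they all have self-intersection at most $-5$.
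\end{abstract}

\maketitle

\section{Introduction}

The classification of symplectic fillings began with the theorem of M.~Gromov, Y.~Eliashberg and D.~McDuff~\cite{Gr,El,Mc1} that the ball is the only minimal filling of the standard $3$-sphere. This sphere is the link of a smooth point. The link of any normal complex surface singularity also carries a natural contact structure, the \emph{Milnor fillable} one, and it is filled by the minimal resolution and by the Milnor fibers of smoothings. A basic problem is to understand how an arbitrary minimal filling is related to these examples.

For quotient singularities the answer is known. Their fillings were classified by P.~Lisca~\cite{Li}, H.~Ohta and K.~Ono~\cite{OO2}, and M.~Bhupal and K.~Ono~\cite{BOn}, and all of them are Milnor fibers~\cite{NP,PPSU}. Using Lefschetz fibrations, M.~Bhupal and B.~Ozbagci~\cite{BOz} in the cyclic case, and H.~Choi and J.~Park~\cite{CP1} in general, proved that each of them is obtained from the minimal resolution by rational blowdowns. Thus the minimal resolution is a distinguished filling from which the others descend.

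Beyond quotient singularities this picture breaks down. Some minimal fillings are not rational blowdowns of the resolution~\cite{CP2}, some do not come from Milnor fibers~\cite{PS}, and every cusp singularity has infinitely many~\cite{KO}. Moreover, the usual methods of classification require a rational or ruled compactification, or an open book with planar pages, and neither is available for a general singularity. The goal of this article is to show that the minimal resolution nevertheless keeps its distinguished position for \emph{every} normal surface singularity. All fillings below are strong, and $e$ and $\sigma$ denote the Euler characteristic and the signature.

\begin{thm}\label{main}
Let $\tX$ be the minimal resolution of a normal surface singularity, and let $W$ be a minimal symplectic filling of its link. Then
\[
2e(W)+3\sigma(W)\ \geq\ 2e(\tX)+3\sigma(\tX),
\]
and equality holds if and only if $W$ is symplectic deformation equivalent to $\tX$.
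\end{thm}

There is no hypothesis on the genera of the exceptional curves or on the shape of the resolution graph. In particular, a minimal filling which is homeomorphic to the minimal resolution, as an oriented manifold, is always diffeomorphic to it.

\begin{remark}
A.~Stipsicz~\cite{St} proved that $2e+3\sigma$ is bounded below on the Stein fillings of a contact $3$-manifold, and this was extended to exact and to minimal fillings in~\cite{LMY,LM}. Those bounds depend on the choice of a cap, and they identify neither the minimum nor the minimizers. In algebraic geometry, H.~Laufer~\cite{La} and J.~Koll\'ar and N.~Shepherd-Barron~\cite{KSB} characterized simultaneous resolution by the constancy of $K^2$. Theorem~\ref{main} is a symplectic counterpart of their criterion.
\end{remark}

For rational singularities we can also say where a filling differs from the resolution. We write $E_v$, $v\in V$, for the exceptional curves and put $b_v=-E_v^2$.

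\begin{thm}\label{rational}
Let $W$ be a minimal symplectic filling of the link of a rational surface singularity.
\begin{enumerate}
\item We have $b_2(W)\leq b_2(\tX)$, with equality only if $W$ is symplectic deformation equivalent to $\tX$.
\item Up to symplectic deformation, $W$ is obtained from $\tX$ by replacing neighborhoods of pairwise disjoint connected configurations $\bigcup_{v\in S_j}E_v$ with minimal fillings $W_j$ of their boundaries which satisfy
\[
2\,b_2(W_j)\ \leq\ \sum_{v\in S_j}(4-b_v).
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{four}
Consider a rational surface singularity with $b_v\geq 4$ for all $v$. Up to symplectic deformation, every minimal symplectic filling of its link is obtained from $\tX$ by rationally blowing down a set of pairwise disjoint exceptional $(-4)$-curves, and it is diffeomorphic to a Milnor fiber. If $b_v\geq 5$ for all $v$, then $\tX$ is the only minimal filling.
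\end{cor}

\begin{remark}
The last assertion is the symplectic form of Koll\'ar's prediction~\cite{Ko} that such singularities have a single smoothing component. O.~Plamenevskaya~\cite{Pl} proved it when the fundamental cycle is reduced, which is exactly the case in which the link is planar~\cite{GGP}. Corollary~\ref{four} allows any number of bad vertices, that is, vertices whose valence exceeds $b_v$.
\end{remark}

In order to prove these results, we first embed $\tX$ in a minimal surface of general type and replace it with a smaller and smaller copy of $W$. By a theorem of C.~Taubes, the canonical class of the resulting manifold is represented by a pseudoholomorphic curve. In the limit this curve becomes complex analytic near the singular point, so it has a proper transform in the resolution. Comparing the genera of the two curves gives the inequality. Next we show that, unless $2e+3\sigma$ has grown by a definite amount, the canonical curve meets $W$ in a disk which behaves like a normal disk of some $E_v$. Finally, we cut out this disk and obtain a filling for the configuration with $E_v$ deleted, so that we can argue by induction. The known classifications for the $3$-sphere, rational double points and $L(4,1)$ enter only as the base of this induction.

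Taubes' curve was applied to fillings of rational double points by Ohta and Ono~\cite{OO1}, and caps of general type were used by Stipsicz~\cite{St}. Our cutting step is in the spirit of the removal of Lagrangian disks in~\cite{CET} and of the splitting theorem of~\cite{ChM}, although it uses neither.

The article is organized as follows. Section~2 sets up the notation and the operation of replacing a subconfiguration, and Section~3 reviews the results on fillings that we quote. We study the canonical curve in Section~4. In Section~5 we carry out the cutting step and prove the theorems.

\section{Generalities on normal surface singularities}

\subsection{Links and minimal resolutions}\label{links}

For the sake of induction, $X$ denotes a finite disjoint union of germs of normal surface singularities. We embed each germ in an affine space and write $\rho$ for the squared distance to the singular point. The \emph{link} is $L=\{\rho=\eps\}$ for small $\eps$, with the contact structure given by its complex tangencies. Let $\tX\to X$ be the minimal resolution. We also write $\tX$, or $\tX_\eps$, for the compact part $\{\rho\leq\eps\}$.

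The components of the exceptional curve $E=\bigcup_{v\in V}E_v$ may be singular and need not cross normally. They form a basis of the negative definite lattice $H_2(\tX;\ZZ)$. The canonical class satisfies $K\cdot E_v\geq 0$, and we put
\[
\kappa(X)=\sum_{v\in V}K\cdot E_v .
\]
Thus $\kappa(X)=0$ if and only if $X$ consists of rational double points.

Let $B\subset E$ be the finite set consisting of the singular points of $E$ and the points where the pullback of the maximal ideal is not principal. A \emph{curvette at $E_v$} is a germ $\Delta$ of a smooth holomorphic curve meeting $E$ transversely at a point of $E_v\setminus B$. For small $\eps$ it is a properly embedded disk in $\tX_\eps$. Since the intersection form is nondegenerate, the restriction $H^2(\tX;\RR)\to H^2(L;\RR)$ vanishes, and $\partial\Delta$ bounds a rational $2$-chain $G$ in $L$. The class
\begin{equation}\label{classa}
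a=[\Delta-G]\in H_2(\tX;\QQ)
\end{equation}
satisfies $a\cdot E_w=\Delta\cdot E_w$ for all $w$. In particular $\Delta\cdot a=a^2<0$.

\begin{lem}\label{artin}
If $X$ is rational, then $K\cdot x<-x^2$ for every nonzero $x\in H_2(\tX;\ZZ)$.
\end{lem}

\begin{proof}
Write $x=x_+-x_-$, where $x_\pm$ are effective with no common component. Then
\[
x\cdot(K+x)=x_+\cdot(K+x_+)+(x_-^2-K\cdot x_-)-2\,x_+\cdot x_- .
\]
The first term is negative if $x_+\neq0$, by Artin's criterion $p_a(x_+)\leq 0$~\cite{Ar1}. The second is negative if $x_-\neq 0$, and the third is never positive.
\end{proof}

\subsection{Symplectic fillings}

A \emph{filling} of a closed contact $3$-manifold $M$ is a strong symplectic filling without closed components, together with an identification of its boundary with $M$. Neither manifold is assumed connected. Two fillings are \emph{equivalent} if, after a diffeomorphism respecting the identifications, their symplectic forms are joined by a path of strong fillings. A filling is \emph{minimal} if it contains no symplectic $(-1)$-sphere. This property is invariant under equivalence (see~\cite{Mc1}). The \emph{defect} of a filling $W$ of $L$ is
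\[
\delta(W)=\bigl(2e(W)+3\sigma(W)\bigr)-\bigl(2e(\tX)+3\sigma(\tX)\bigr).
\]

It will be convenient to glue almost complex structures rather than symplectic forms. Let $M=\{\varphi=c\}$ be a compact regular level set of a strictly plurisubharmonic function on a complex surface. A \emph{tame filling} of $M$ is a compact almost complex $4$-manifold $(W,J)$ with a collar identified biholomorphically with $\{c-\eta\leq\varphi\leq c\}$, such that $J$ is tamed by a symplectic form which is exact on the collar. The next lemma is standard.

\begin{lem}\label{tame}
A tame filling admits a taming symplectic form which equals $dd^c\varphi$ near the boundary. The resulting filling is unique up to equivalence, and it is unchanged under deformations through tame fillings. Every filling of $M$ is equivalent to one of this kind.
\end{lem}

\begin{proof}
Let $\omega$ tame $J$, with $\omega=d\lambda$ on the collar. Choose a convex function $\chi$ which is constant near $c-\eta$ and has slope $1$ on $[c-\eta/2,c]$. Choose a cutoff $\beta$ which is $1$ on $\{\varphi\leq c-\eta/2\}$ and $0$ near $M$. For small $s>0$, the form $s\,d(\beta\lambda)+dd^c\chi(\varphi)$, extended by $s\omega$, tames $J$. Two taming forms which agree near the boundary are joined by a linear path, and tameness is an open condition. This proves the first two assertions. For the last, attach a piece of the symplectization, rescale, and extend the complex structure of the collar to a tame almost complex structure.
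\end{proof}

The same applies when $M$ moves through strictly pseudoconvex hypersurfaces, which we then identify by Gray's theorem.

\subsection{Replacing a subconfiguration}\label{replace}

Let $q$ be a point of a normal surface, let $\rho_q$ be the squared distance to $q$ in a local embedding, and let $f$ be strictly plurisubharmonic near $q$. Take a cutoff $\beta$ equal to $1$ near $q$, a small $\eta>0$ and a large $R$. The regularized maximum
\begin{equation}\label{max}
\max\nolimits_{\mathrm{reg}}\,(f+\eta\beta\log\rho_q,\ \rho_q-R)
\end{equation}
is strictly plurisubharmonic. It equals $f$ outside the support of $\beta$ and equals $\rho_q-R$ near $q$. Hence any K\"ahler form can be modified so as to equal $dd^c\rho_q$ near $q$.

For $S\subset V$, let $P_S$ be obtained from $\tX$ by contracting $E_S=\bigcup_{v\in S}E_v$. Let $X_S$ be the union of the germs of $P_S$ at its singular points $q$, and let $L_S$ be its link. A neighborhood of $E_S$ is the minimal resolution $\tX_S$ of $X_S$. Choose a K\"ahler form on $P_S$ which equals $dd^c\rho_q$ near each $q$. It is exact near $L$ by Section~\ref{links}. Given a filling $W'$ of $L_S$, we remove small sublevel sets of the functions $\rho_q$ and glue in $W'$. By Lemma~\ref{tame}, this gives a well-defined equivalence class of fillings of $L$, which we denote by
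\[
\tX[W'].
\]
A rational blowdown is the case in which $W'$ is a rational homology ball. Comparing almost complex structures, we see that $\tX[\tX_S]$ is equivalent to $\tX$, and that $\tX[\tX_S[W'']]$ is equivalent to $\tX[W'']$ if $W''$ fills $L_{S'}$ for some $S'\subset S$. By the additivity of $e$ and $\sigma$,
\begin{equation}\label{additive}
\delta(\tX[W'])=\delta(W').
\end{equation}

\section{Review of known results}

We state here the four results on symplectic $4$-manifolds on which our argument rests. The first comes from filling the belt sphere of a handle by holomorphic disks.

\begin{thm}[\cite{El}; see also \cite{CE,GNW}]\label{onehandle}
Let $M'$ be obtained from a closed, possibly disconnected, contact $3$-manifold $M$ by attaching a Weinstein $1$-handle. Then every minimal filling of $M'$ is equivalent to the union of a filling of $M$ and this handle.
\end{thm}

\begin{thm}\label{base}
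Let $W$ be a connected minimal filling.
\begin{enumerate}
\item \textup{(\cite{Gr,El,Mc1,Mc2})} If a component of $\partial W$ is the standard $3$-sphere, then $W$ is equivalent to the ball.
\item \textup{(\cite{OO2})} If $\partial W$ is the link of a rational double point, then $W$ is equivalent to the minimal resolution.
\item \textup{(\cite{Mc1})} If $\partial W$ is the link $L(4,1)$ of a $(-4)$-curve and $b_2(W)=0$, then $W$ is equivalent to the standard rational ball, the complement of a conic in $\mathbb{CP}^2$.
\end{enumerate}
\end{thm}

These statements are often phrased without an identification of the boundary. They are proved by closing up $W$ with a fixed neighborhood of a compactifying divisor $D$ and showing that the resulting pair is unique up to deformation. Here $D$ is a sphere, a chain of spheres or a star of spheres with three arms. After composing with an automorphism of the singularity if arms are permuted, an equivalence of pairs can be isotoped to the identity near $D$. This gives the form stated above.

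\begin{thm}[\cite{Ne,OS}]\label{lspace}
If a boundary component of a connected filling $W$ is the link of a rational singularity, then $\partial W$ is connected and $W$ is negative definite.
\end{thm}

In this situation $b_1(W)=0$, since otherwise $W$ would have a connected double cover with disconnected boundary. Hence, for a single rational singularity,
\begin{equation}\label{defectb2}
\delta(W)=b_2(\tX)-b_2(W),\qquad \kappa(X)=\sum_{v\in V}(b_v-2).
\end{equation}

\begin{thm}[\cite{T1}]\label{taubes}
Let $(Z,\omega)$ be a closed connected symplectic $4$-manifold with $b_2^+>1$. For a dense set of compatible almost complex structures, the canonical class is represented by a possibly empty sum $\sum n_jC_j$ of pairwise disjoint, connected, embedded pseudoholomorphic curves, where $n_j=1$ unless $C_j$ is a torus of square zero.
\end{thm}

By the adjunction formula, such curves satisfy
\begin{equation}\label{genus}
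C_j^2=g(C_j)-1,\qquad K_Z^2=\sum_j\bigl(g(C_j)-1\bigr).
\end{equation}

\section{Canonical curves in minimal symplectic fillings}

\begin{defn}
A curvette $\Delta$ \emph{survives} in a filling $W$ of $L$ if the following holds for arbitrarily small $\eps$. There is a filling equivalent to $W$, whose collar is a collar of $\partial\tX_\eps$ with the form $dd^c\rho$, containing an embedded symplectic disk $\Delta'$ which coincides with $\Delta$ in the collar and induces the same normal framing on $\partial\Delta$ as $\Delta$ does.
\end{defn}

As the first step towards the main theorem, we prove the following alternative.

\begin{prop}\label{key}
Let $W$ be a minimal filling of the link of $X$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] Some curvette survives in $W$.
\item[(b)] $2\delta(W)\geq\kappa(X)$.
\item[(c)] There is a nonzero $x\in H_2(\tX;\ZZ)$ with $\delta(W)\geq K\cdot x\geq -x^2$.
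\end{enumerate}
\end{prop}

\subsection{A cap of general type}

\begin{lem}\label{cap}
Every normal surface singularity is the only singular point of a projective surface $Y$ whose minimal resolution $Z$ has $K_Z$ nef, $K_Z^2>0$ and $p_g(Z)>0$.
\end{lem}

\begin{proof}
Isolated singularities are algebraic~\cite{Ar2}, so ours is the only singular point of some projective surface $Y_0$. Let $Z_0$ be its minimal resolution and let $H$ be the pullback of a very ample divisor. By the cone theorem, each $K_{Z_0}$-negative extremal ray is spanned by a curve $A$ with $K_{Z_0}\cdot A\geq-3$. Such a curve is not contained in $E$, so $H\cdot A\geq1$. Hence $K_{Z_0}+3H$ is nef.

For large $k$, let $Z$ be the double cover of $Z_0$ branched along a smooth member of $|2kH|$ disjoint from $E$. Its canonical class is the pullback of $K_{Z_0}+kH$, which is nef, big and effective. The corresponding double cover of $Y_0$ has two copies of the singularity, and we obtain $Y$ by resolving one of them.
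\end{proof}

We apply Lemma~\ref{cap} to each germ of $X$, and we write $Y$ and $Z$ for the disjoint unions. We identify $Z\setminus E$ with the smooth part of $Y$. Choose a K\"ahler form $\omega$ on $Y$ which equals $dd^c\rho$ on a small neighborhood $U=\{\rho\leq\eps_0\}$ of the singular points.

The Liouville field $\nabla\rho$ has no zeros on the smooth part of $U$, and $d\rho(\nabla\rho)$ is bounded by a constant times $\rho$. So its backward flow is complete and identifies the smooth part of $U$ with the half-symplectization $(-\infty,0]\times L$. For $t\geq1$, let $U_t\subset U$ consist of $(-\infty,-t)\times L$ and the singular points. After normalizing the contact form on $\partial W$, we form the closed symplectic manifold
\[
(Z_t,\omega_t)=(Y\setminus U_t,\ \omega)\ \cup\ (W,\ e^{-t}\omega_W).
\]
Since $K^2=2e+3\sigma$ on a closed almost complex $4$-manifold,
\begin{equation}\label{Ksquare}
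K_{Z_t}^2-K_Z^2=\delta(W).
\end{equation}
The rational classes of $Z$ orthogonal to all $E_v$ are represented in $Y\setminus U$. Hence every component of $Z_t$ has $b_2^+\geq 3$. The class $[\omega_t]$ is the sum of a fixed class supported in $Y\setminus U$ and $e^{-t}$ times a fixed class supported in $W$. Therefore $K_{Z_t}\cdot[\omega_t]\leq\Lambda$ for a constant $\Lambda$ independent of $t$.

\begin{lem}\label{generic}
There is an almost complex structure $J$ on $Z$, equal to the complex structure over $U$ and compatible with $\omega$ away from $E$, with the following property. If $A\not\subset E$ is a closed irreducible $J$-curve with $\omega(A)\leq\Lambda$ and geometric genus $g(A)$, then
\begin{equation}\label{index}
0<K_Z\cdot A\leq g(A)-1\leq A^2 .
\end{equation}
If $K_Z\cdot A=A^2$, then $A$ is embedded and its germs along $E$ are curvettes.
\end{lem}

\begin{proof}
Let $J$ be a generic small perturbation of the complex structure $J_0$, supported outside $U$. By the maximum principle $A$ meets the complement of $U$, so its normalization is a regular simple curve. Its index $2(g(A)-1-K_Z\cdot A)$ is therefore nonnegative. The adjunction inequality $A^2+K_Z\cdot A\geq 2g(A)-2$ now gives $g(A)-1\leq A^2$.

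If $K_Z\cdot A=A^2$, then $A$ is embedded and has index zero. By unique continuation, variations of $J$ outside $U$ suffice to move the holomorphic $1$-jet of $A$ at any given point in an arbitrary direction (see \cite[\S3.4]{MS} and \cite[\S6]{CM}). Thus passing through $B$ and being tangent to $E$ are conditions of real codimension two. For generic $J$, no curve of index zero satisfies either of them.

It remains to prove that $K_Z\cdot A>0$. The surface $Z$ has a K\"ahler form $\omega'$ in a class $[\omega]-\sum\eta_vE_v$ with all $\eta_v>0$. Since $A\cdot E_v\geq0$, we have $\omega'(A)\leq\Lambda$. By Gromov compactness for currents, if $J$ is close enough to $J_0$, then every $J$-curve with this area bound is homologous to a nonzero effective $J_0$-divisor. As $K_Z$ is nef, we get $A^2\geq K_Z\cdot A\geq0$. As $K_Z$ has positive square on each component of $Z$, the Hodge index theorem excludes $K_Z\cdot A=0$.
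\end{proof}

\subsection{The limit of the canonical curves}

Fix $J$ as in Lemma~\ref{generic}. For $t=1,2,\dots$, extend $J$ from $Y\setminus U_t$ to a compatible almost complex structure on $Z_t$, and perturb it to a structure $J_t$ to which Theorem~\ref{taubes} applies. We take the perturbations so small that $J_t\to J$ in $C^\infty_{\mathrm{loc}}(Z\setminus E)$ and $\rho$ remains strictly plurisubharmonic for $J_t$ on $U\setminus U_t$. Let $C_t$ be the curve given by Theorem~\ref{taubes}. Its area is at most $\Lambda$.

For a closed oriented surface $F$, let $\chi_-(F)$ denote the sum of $2g-2$ over its components of positive genus $g$.

\begin{lem}\label{limit}
For each $t$, let $F_t$ be a union of components of $C_t$, each taken with multiplicity one. After passing to a subsequence, $F_t$ converges on compact subsets of $Z\setminus E$, as a current and as a set, to a possibly empty finite sum $F=\sum m_iA_i$. Here the $A_i\not\subset E$ are distinct closed irreducible $J$-curves in $Z$ satisfying \eqref{index}, and for large $t$,
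\[
\chi_-(F_t)\ \geq\ 2\sum_i m_i\bigl(g(A_i)-1\bigr).
\]
\end{lem}

\begin{proof}
Local Gromov compactness for currents \cite[Proposition~3.3]{T2} gives a limit on $Z\setminus E$ of area at most $\Lambda$. In the punctured neighborhood $U$ its support is a complex analytic curve. By the Remmert--Stein theorem, this curve extends analytically across the singular points. Its proper transform in $Z$ gives $F$.

In the normalization $\widehat A_i$, choose an open disk $D_i$ containing the preimages of $E$ and of the singular points of $\bigcup_j A_j$. The compact surfaces $\widehat A_i\setminus D_i$ are disjointly embedded in $Z\setminus E$. Choose disjoint closed normal disk bundles $T_i$ over them which meet $\bigcup_jA_j$ only in their zero sections. For large $t$, the surface $F_t$ misses the boundary circles of the fibers of $T_i$ and has intersection number $m_i$ with a fiber. The projection of $T_i$ therefore defines a continuous map
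\[
f_i\colon F_t\longrightarrow \widehat A_i/\overline{D_i}\cong\widehat A_i
\]
of degree $m_i$, which is constant outside $T_i$.

Choose disjoint subsurfaces of $F_t$ containing the compact sets $F_t\cap T_i$ in their interiors, and cap off their boundaries with disks. We obtain closed surfaces $F_{t,i}$ with $\sum_i\chi_-(F_{t,i})\leq\chi_-(F_t)$, because compression along a circle does not increase $\chi_-$. The map $f_i$ induces a map $F_{t,i}\to\widehat A_i$ of degree $m_i$. Kneser's inequality~\cite{Kn} gives $\chi_-(F_{t,i})\geq m_i\,\chi_-(\widehat A_i)$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

We first apply Lemma~\ref{limit} to the union of the spheres and tori in $C_t$. Here $\chi_-=0$, whereas $g(A_i)\geq2$ by \eqref{index}, so the limit is empty. For large $t$ these components therefore avoid the closure of $Y\setminus U$, and by the maximum principle they lie in $W$. A sphere among them would have square $-1$ by \eqref{genus}. Since $W$ is minimal, there is none.

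From now on, let $F_t$ be the union of the components of genus at least two, and let $F=\sum m_iA_i$ be its limit. By \eqref{genus},
\begin{equation}\label{euler}
\chi_-(F_t)=-e(F_t)=2K_{Z_t}^2 .
\end{equation}
For large $t$, the cycles $F_t$ and $F$ have the same class in $H_2(Y,U;\ZZ)\cong H^2(Y\setminus U;\ZZ)$. This class is the restriction of the canonical class, because $F_t=C_t$ outside $U$. By the exact sequence of the pair $(Z,\tX)$,
\[
[F]=K_Z+x\qquad\text{for some }x\in H_2(\tX;\ZZ).
\]
Lemma~\ref{limit}, \eqref{euler} and \eqref{index} give $K_{Z_t}^2\geq\sum m_i(g(A_i)-1)\geq K_Z\cdot F$. In view of \eqref{Ksquare}, this says that
\[
\delta(W)\geq K\cdot x .
\]
On the other hand,
\begin{equation}\label{dimension}
x\cdot(K+x)=F^2-K_Z\cdot F=\sum_i m_i\bigl(m_iA_i^2-K_Z\cdot A_i\bigr)+2\sum_{i<j}m_im_j\,A_i\cdot A_j ,
\end{equation}
and every term on the right is nonnegative, by \eqref{index} and positivity of intersections. So (c) holds if $x\neq0$.

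Suppose that $x=0$. Then every term in \eqref{dimension} vanishes. Since $A_i^2\geq K_Z\cdot A_i>0$, the curves $A_i$ are disjoint and satisfy $m_i=1$ and $A_i^2=K_Z\cdot A_i$. By Lemma~\ref{generic}, $F$ is a smooth curve in the class $K_Z$, and for small $\eps$ it meets $\tX_\eps$ in exactly $\kappa(X)$ disjoint curvettes. In particular $e(F)=-2K_Z^2$.

As the limit is smooth and has multiplicity one, Allard's regularity theorem shows that $F_t\to F$ smoothly on compact subsets of $Z\setminus E$. Fix a small $\eps$ and take $t$ large. Let $W_t\subset Z_t$ be the region bounded by $\{\rho=\eps\}$ which contains $W$. It is a filling equivalent to $W$. After a small isotopy through symplectic surfaces, we may assume that $F_t$ coincides with $F$ on a collar of $\partial W_t$ and outside $W_t$. Then $F_t$ is obtained from $F$ by replacing $\kappa(X)$ disks with the surface $\Sigma=F_t\cap W_t$. By \eqref{Ksquare} and \eqref{euler},
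\begin{equation}\label{count}
2\delta(W)=\kappa(X)-e(\Sigma).
\end{equation}
If (b) fails, then $e(\Sigma)>0$. Since $\Sigma$ contains no sphere, one of its components is a disk $\Delta'$. In the collar it coincides with one of the curvettes $\Delta$ of $F$.

It remains to compare the framings. Let $f$ be the Euler number of the normal bundle of $\Delta'$ relative to the framing induced by $\Delta$. Let $a=[\Delta-G]$ be as in \eqref{classa}, and put $a'=[\Delta'-G]\in H_2(Z_t;\QQ)$. The line bundles associated with $F$ and $C_t$ agree over the collar. They restrict to the normal bundles of $\Delta$ and $\Delta'$, because the components of these curves are embedded and disjoint. Hence
\[
C_t\cdot a'-F\cdot a=f .
\]
The canonical bundles of $Z$ and $Z_t$ also agree over the collar. Over each disk they are the tensor product of its cotangent and conormal bundles. Hence
\[
K_{Z_t}\cdot a'-K_Z\cdot a=-f .
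\]
Since $[C_t]=K_{Z_t}$ and $[F]=K_Z$, we conclude that $f=0$. Finally, $F$ has only finitely many curvettes, so one of them occurs for arbitrarily small $\eps$. Thus (a) holds. \qed

\begin{example}
For a $(-4)$-curve we have $\kappa=2$, and the rational ball has defect $1$. Equality holds in (b), and \eqref{count} reflects the fact that the two curvettes are joined into an annulus. For a simple elliptic singularity of degree $d\leq9$, a Milnor fiber has defect $d$, and both inequalities in (c) are equalities for $x=E$.
\end{example}

\section{Decompositions of minimal symplectic fillings}

The second step is to show that a surviving curvette allows us to delete a vertex of the resolution graph.

\begin{prop}\label{cut}
Suppose that a curvette at $E_v$ survives in a minimal filling $W$, and put $S=V\setminus\{v\}$. Then $W$ is equivalent to $\tX[W']$ for a minimal filling $W'$ of $L_S$.
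\end{prop}

Topologically, the complement of a curvette in $\tX$ is obtained from $\tX_S$ by adding handles of index at most one. We first realize this decomposition by a plurisubharmonic function.

\subsection{The complement of a curvette}

Let $\Delta$ be a curvette at $E_v$. Let $P$ be the component of $P_S$ containing the image $C$ of $E_v$, and put $P_\eps=\{\rho\leq\eps\}\subset P$. The other germs of $X$ play no role in the construction. Let $Q\subset C$ be the image of $B\cap E_v$. This finite set contains all the singular points of $P$.

Let $m$ be the order of vanishing of the maximal ideal along $E_v$, and put $r=\rho^{1/m}$. This function is plurisubharmonic, because $\log\rho$ is. It is smooth on $P\setminus Q$: in local coordinates $(z,w)$ with $C=\{w=0\}$,
\begin{equation}\label{local}
r=|w|^2e^{u}
\end{equation}
for a smooth function $u$.

The line bundle $\mathcal{O}(\Delta)$ has positive degree on the only exceptional curve $C$ of $P$, so it carries a metric of positive curvature near $C$. We start with $-\log\|s_\Delta\|^2$, where $s_\Delta$ is the section defining $\Delta$, apply \eqref{max} at each point of $Q$, and add the constant $R$. This gives a strictly plurisubharmonic function $\psi$ on $P\setminus\Delta$ such that:
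\begin{itemize}
\item $\psi=\rho_q$ near each $q\in Q$, and $\psi>0$ away from $Q$;
\item if $\Delta=\{z=0\}$ locally, then $\psi+\log|z|^2$ is smooth, and $dd^c\psi$ extends across $\Delta$ as a K\"ahler form.
\end{itemize}

\begin{lem}\label{morse}
There is an open neighborhood $N$ of $Q\cup(\Delta\cap C)$ such that $d\psi+s\,dr\neq0$ on $N\setminus(Q\cup\Delta)$ for all $s\geq0$. Furthermore, for every sufficiently small $\eps$ there is a constant $\mu>0$ with the following property. Let $h$ be a smooth convex function such that $h(r)=\mu r$ on $P_{\eps/2}$, and put
\[
\varphi=\psi+h(r).
\]
Then the critical points of $\varphi$ on $P_\eps\setminus(Q\cup\Delta)$ lie in $P_{\eps/2}\setminus N$, and at each of them the Hessian is positive definite on a $3$-dimensional subspace.
\end{lem}

\begin{proof}
Away from $C$ the form $dr$ is a positive multiple of $d\rho$, and along $C$ it vanishes. Near $q\in Q$ it therefore suffices to show that $d\rho_q+s\,d\rho\neq0$ for all $s\geq0$. We use Milnor's argument~\cite[\S3]{Mi}. If the points where this fails accumulated at $q$, the curve selection lemma would give a real analytic arc of such points starting at $q$. Along an initial part of this arc, $\rho_q$ has positive derivative and $\rho$ has nonnegative derivative. This is a contradiction.

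Near $\Delta\cap C$, choose the coordinates in \eqref{local} so that $\Delta=\{z=0\}$. By adding a bounded multiple of $\operatorname{Re}(w\,\partial_w)$ to the unit radial field of the $z$-plane, we obtain a bounded vector field $\zeta$ with $dr(\zeta)=0$. Since $d\psi(\zeta)=-2/|z|+O(1)$, the first assertion follows.

For small $\eps$, the set $P_\eps\setminus N$ is covered by finitely many charts as in \eqref{local}, on which $\psi$ and $u$ have bounded derivatives and $|dr|\geq c_1|w|$ for some $c_1>0$. Since $h'\geq\mu$, a critical point of $\varphi$ satisfies $|w|=O(1/\mu)$. For large $\mu$ it thus lies in the interior of $P_{\eps/2}$, where $\varphi=\psi+\mu r$. With respect to the real $z$- and $w$-planes, the Hessian at this point has the block form
\[
\begin{pmatrix}
\operatorname{Hess}_z\psi+O(1/\mu)&O(1)\\
O(1)&2\mu e^{u}I+O(1)
\end{pmatrix}.
\]
The trace of $\operatorname{Hess}_z\psi$ has a positive lower bound, because $\psi$ is strictly plurisubharmonic. So for large $\mu$ the matrix is positive definite on the span of the $w$-plane and an eigenvector for the larger eigenvalue of $\operatorname{Hess}_z\psi$.
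\end{proof}

\subsection{Proof of Proposition~\ref{cut}}

Let $\Delta$ be the surviving curvette. Take $\eps$ small enough for Lemma~\ref{morse}, and represent $W$ by a filling $(W,\omega)$ with a disk $\Delta'$ as in the definition of survival.

\smallskip
\emph{Step 1: A common open subset.}
Extend the identification of the collars to a diffeomorphism $\Delta\to\Delta'$. Choose a tame complex structure on $TW|_{\Delta'}$ which is standard over the collar and for which this diffeomorphism is holomorphic. Since the framings agree, its differential extends to a complex linear isomorphism $T\tX|_\Delta\to TW|_{\Delta'}$ which is the identity over the collar. By the tubular neighborhood theorem, this isomorphism is induced by an embedding
\[
O\hookrightarrow W,
\]
where $O\subset\tX_\eps$ is the union of a collar and a thin tubular neighborhood of $\Delta$. If $O$ is thin enough, then $\omega$ tames its complex structure. We extend this structure to a tame almost complex structure on $W$.

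We claim that $\omega$ is exact on $O\setminus\Delta$. Up to homotopy, $O$ is $L$ with one $2$-cell attached, so the kernel of $H^2(O;\RR)\to H^2(L;\RR)$ has dimension at most one. This kernel contains both $[\omega]$ and the class dual to $\Delta$. The latter is nonzero, since it takes the value $a^2$ on the cycle \eqref{classa}, which lies in $O$. Thus $[\omega]$ is a multiple of the class dual to $\Delta$, and the claim follows.

\smallskip
\emph{Step 2: Removing the disk.}
We regard the relevant component of $O$ as a subset of $P_\eps$. Choose $c$ larger than the maximum of $\psi+\mu r$ on the compact sets $P_\eps\setminus O$ and $P_{\eps/2}\setminus N$. Choose $h$ in Lemma~\ref{morse} so that $h(r)=\mu r$ outside the collar and $\varphi>c$ on $\partial P_\eps$. Then $M=\{\varphi=c\}$ is a closed strictly pseudoconvex hypersurface, and
\[
T=\{\varphi\geq c\}\cup\Delta
\]
is a compact subset of $O$. Hence $W=\Omega\cup_M T$ for a compact domain $\Omega\subset W$.

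By Step~1, $\Omega$ is a tame filling of the union of $M$ and the links of the other germs of $X$. By Lemma~\ref{tame}, it has a taming form which equals $dd^c\varphi$ near $M$. This form extends over $T$ as the K\"ahler form $dd^c\varphi$, which is exact near $L$. The resulting form on $W$ tames the same almost complex structure as $\omega$, so it defines an equivalent filling. In particular $\Omega$ is minimal.

\smallskip
\emph{Step 3: Removing the $1$-handles.}
Choose $c_0>0$ so small that $\{\psi\leq c_0\}$ is a union of sets $\{\rho_q\leq c_0\}$ contained in $N$. By Lemma~\ref{morse}, after a $C^2$-small perturbation near its critical set, $\varphi$ is a strictly plurisubharmonic Morse function on $\{c_0\leq\varphi\leq c\}$ with all indices at most one. If we delete small balls around the local minima, this Stein cobordism consists of Weinstein $1$-handles only. Its lower boundary consists of the links of the points $q\in Q$ and some standard $3$-spheres.

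By Theorem~\ref{onehandle}, $\Omega$ is equivalent to the union of this cobordism and a filling $W''$. The deformation can be taken constant near $\partial\Omega$, after attaching a collar and rescaling, and so it extends over $T$. Thus $W''$ lies in a filling equivalent to $W$, and it is minimal. By Theorem~\ref{base}(1), each spherical boundary component of $W''$ bounds a standard ball, and we put these balls back. The remaining components form a minimal filling $W'$ of $L_S$.

We have shown that $W$ is equivalent to the filling obtained from $P_S$ by inserting $W'$ at its singular points, where in $P$ the gluing is along $\{\varphi=c_0\}$. By the first assertion of Lemma~\ref{morse}, the hypersurfaces $\{\psi+s\,h(r)=c_0\}$, $0\leq s\leq1$, are smooth and strictly pseudoconvex. Together with the K\"ahler forms $dd^c(\psi+s\,h(r))$, they deform this gluing to the one of Section~\ref{replace}. Hence $W$ is equivalent to $\tX[W']$. \qed

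\subsection{General singularities}

We can now combine the two steps.

\begin{proof}[Proof of Theorem~\ref{main}]
We apply Proposition~\ref{cut} as long as some curvette survives. Each application deletes a vertex, so the process stops. By Section~\ref{replace} and Proposition~\ref{key}, $W$ is then equivalent to $\tX[W']$, where $W'$ is a minimal filling of $L_S$ for some $S\subset V$, and either $S$ is empty or $W'$ satisfies (b) or (c) for $X_S$. In every case \eqref{additive} gives $\delta(W)=\delta(W')\geq0$.

Suppose that $\delta(W)=0$. Alternative (c) is impossible, because $-x^2>0$. Hence $\kappa(X_S)=0$, and $X_S$ is a possibly empty union of rational double points. By Theorem~\ref{lspace}, each component of $W'$ has connected boundary. By Theorem~\ref{base}(2), $W'$ is equivalent to $\tX_S$. Therefore $W$ is equivalent to $\tX[\tX_S]$, that is, to $\tX$. The converse is clear.
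\end{proof}

\subsection{Rational singularities}

In the rational case, Lemma~\ref{artin} removes alternative (c) altogether.

\begin{proof}[Proof of Theorem~\ref{rational}]
Part (1) follows from Theorem~\ref{main} and \eqref{defectb2}.

We prove (2) by induction on the number of exceptional curves. Suppose first that a curvette at $E_v$ survives in $W$. By Proposition~\ref{cut}, $W$ is equivalent to $\tX[W']$ with $S=V\setminus\{v\}$. The germs of $X_S$ are rational by Artin's criterion. By Theorem~\ref{lspace}, $W'$ is a disjoint union of minimal fillings of their links, and we apply the induction hypothesis to each of them.

If no curvette survives, then Proposition~\ref{key} and Lemma~\ref{artin} show that (b) holds. By \eqref{defectb2}, this means that
\[
2\bigl(|V|-b_2(W)\bigr)\ \geq\ \sum_{v\in V}(b_v-2).
\]
This is the required inequality, with $S_1=V$ and $W_1=W$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{four}]
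Consider a configuration $S_j$ and a filling $W_j$ given by Theorem~\ref{rational}(2). Since all $b_v\geq4$, the inequality forces $b_v=4$ for every $v\in S_j$, and $b_2(W_j)=0$. In particular no such configuration exists if all $b_v\geq5$, which proves the last assertion.

Write the canonical class of $\tX_{S_j}$ as $K=-\sum_{v\in S_j}a_vE_v$. We have $a_v\geq0$, because the resolution is minimal. The equation $K\cdot E_v=2$ reads
\[
4a_v=2+\sum_{w\in S_j\setminus\{v\}}a_w\,E_w\cdot E_v .
\]
So $a_v\geq1/2$ for all $v$, and the inequality is strict if $v$ has a neighbor in $S_j$. On the other hand, the link is a rational homology sphere, so \eqref{Ksquare} gives $\delta(W_j)=K_{W_j}^2-K^2=-K^2$. Together with \eqref{defectb2}, this yields $|S_j|=2\sum a_v$. Hence $S_j$ is a single vertex, and $W_j$ is the standard rational ball by Theorem~\ref{base}(3).

Finally, contracting the chosen $(-4)$-curves gives a partial resolution with singularities of type $\frac14(1,1)$ and relatively ample canonical class. This is a $P$-resolution. Its $\QQ$-Gorenstein smoothing blows down to a smoothing of $X$, whose Milnor fiber is diffeomorphic to the rational blowdown~\cite{KSB}.
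\end{proof}

\begin{example}
Consider the star-shaped graph with a central $(-4)$-curve and five $(-4)$-curves attached to it. It is rational, and its central vertex is bad, so its link is not planar~\cite{GGP}. By Corollary~\ref{four}, every minimal filling is obtained by rationally blowing down either the central curve or a subset of the five outer curves.
\end{example}

\begin{remark}
The inequality in Theorem~\ref{rational}(2) is an equality for the Milnor fibers of the $\QQ$-Gorenstein smoothings of the chains $[4]$ and $[3,2,\dots,2,3]$. When $(-2)$- or $(-3)$-curves are present, the theorem locates the pieces $W_j$ and bounds their Betti numbers, but it does not classify them. The examples of~\cite{CP2,PS} show that the conclusions of Corollary~\ref{four} fail for general rational singularities.
\end{remark}

\end{document}
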